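# The Burgess bound for arbitrary moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the cubefree hypothesis from Burgess's character sum estimate, for every value of the parameter $r$ and with no loss in the exponents. In particular, every nonprincipal character modulo any $q$ has power-saving cancellation in every interval of length $q^{1/4+\varepsilon}$. We obtain the same threshold for primitive characters twisted by real polynomial phases. The main new ingredient is a bound for tangencies between curves over finite fields.

## 1. Introduction

Let $\chi$ be a nonprincipal character modulo $q$, and let $M$ and $N\ge1$ be integers. Burgess [B1, B2] proved that
$$\sum_{M<n\le M+N}\chi(n)\ll_{r,\varepsilon}N^{1-1/r}q^{\frac{r+1}{4r^2}+\varepsilon}\tag{1}$$
for all $r\ge1$ if $q$ is cubefree, and for $r\le3$ if $q$ is arbitrary. This gives cancellation for $N>q^{1/4+\varepsilon}$ in the first case, but only for $N>q^{1/3+\varepsilon}$ in the second.

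Removing the cubefree hypothesis is a long-standing problem; see [K2] for its history. For general $q$ and $r\ge4$, the best previous result I know is due to Kerr [K2]. Improving on Norton, he proved (1) for primitive $\chi$ with an extra factor $c^{(r-1)/(4r^2)-1/(32r^3)}$, where $c$ is the cubefull part of $q$.

Shorter sums can be treated for special moduli, such as smooth ones; see [CGZ] and its references. The recent quasi-Riemann hypothesis preprint [O] gives stronger bounds for the initial interval $M=0$, as noted in [KPT]. Those bounds do not cover arbitrary $M$, and we do not use them.

**Theorem 1.** *The bound (1) holds for every modulus $q$, every nonprincipal character $\chi$ modulo $q$, all $M,N$, and every integer $r\ge1$.*

Now let $F$ be a real polynomial of degree at most $d$. Put $D=d(d+1)/2$, $e(x)=e^{2\pi ix}$, and
$$S=\sum_{M<n\le M+N}\chi(n)e(F(n)).$$
For prime $q$, Heath-Brown and Pierce [HBP], in combination with [BDG], proved
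$$S\ll_{r,d,\varepsilon}N^{1-1/r}q^{\frac{r+1-D}{4r(r-D)}+\varepsilon}\tag{2}$$
for $r>D$ and $N<q^{1/2+1/(4(r-D))}$. Kerr [K1] treated squarefree $q$, with a weaker exponent unless $q$ has boundedly many prime factors.

**Theorem 2.** *Let $d\ge1$, $r>D$, and let $\chi$ be primitive modulo $q$.*

1. *For every $q$, the bound (2) holds when $N\le q^{1/4+2^{-d-4}}$.*
2. *For cubefree $q$ and $r\ge4$, it holds when $N\le q^{1/2+1/(4(r-D))}$.*

Subdividing the interval, we deduce that $S\ll_{d,\delta}Nq^{-\eta}$, with $\eta=\eta(d,\delta)>0$, for every $q$ and every $N\ge q^{1/4+\delta}$.

### The method

Burgess's method leads to the mean square over $\lambda$ of $\sum_{\mathbf v}\chi(f_{\mathbf v}(\lambda))$, where $f_{\mathbf v}(X)=\prod_{i\le r}(X+v_i)$. Modulo $p^3$, the complete sum attached to a pair $\mathbf v,\mathbf w$ can be too large when the graphs of $f'_{\mathbf v}/f_{\mathbf v}$ and $f'_{\mathbf w}/f_{\mathbf w}$ are tangent over $\mathbb F_p$. Earlier approaches try to count such pairs.

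We do not count them, and we do not prove the usual moment estimate. We show instead that tangencies occupy few points on a typical graph, and we delete the corresponding terms *before* taking the mean square. The deletion depends only on $\lambda$ modulo a small divisor of $q$, so its cost can be controlled.

This handles large primes. Small primes in the cubefull part are absorbed into the shifts if their contribution to $q$ is small. Otherwise $q$ factors well enough for Heath-Brown's $q$-analogue of van der Corput's method [HB].

### Conventions and standard facts

Implied constants may depend on $r$, $d$ and other fixed degrees and orders. We write $A\lesssim B$ if $A\ll_\varepsilon q^\varepsilon B$ for every $\varepsilon>0$. This absorbs a factor $O(1)$ for each prime dividing $q$. We assume $q$ is large.

The symbol $\mathbb E$ denotes a uniform average, and Haar measure on $\mathbb Z_p$ has mass one. On $\mathbb Q_p$, the function $e(\cdot)$ is defined through the $p$-adic fractional part. We use four standard facts; see [IK, Chapters 11–12] and [CGZ] for the first three.

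**(W) Weil's bound.** Let $f,g\in\mathbb F_p(X)$ have bounded degree and let $\psi$ be a character modulo $p$. Then $\sum_x\psi(f(x))e(g(x)/p)\ll p^{1/2}$ if $f$ has a zero or pole whose order is not divisible by the order of $\psi$, or if $g$ has a pole of order prime to $p$.

**(P) Postnikov's formula.** If $\chi$ is primitive modulo $p^k$, there is a unit $C\in\mathbb Z_p$ such that $\chi(1+z)=e(Cp^{-k}\log(1+z))$ for $z\in2p\mathbb Z_p$.

**(S) Stationary phase.** Let $\Psi\in\mathbb Z_p[[X]]$ have coefficients tending to zero, and let its reduction modulo $p$ have degree $n$. For $\kappa\ge1$, the integral $\int_{\mathbb Z_p}e(\Psi(z)/p^\kappa)\,dz$ vanishes if $n=1$. It is $O_n(p^{-\kappa/2})$ if $n=2<p$, or if $\kappa\le2$ and $1\le n<p$.

**(V) Vinogradov's mean value theorem** [BDG]. If $r\ge k(k+1)/2$ and $Z\ge1$, the system $\sum_{a\le r}(z_a^i-z_{r+a}^i)=\delta_i$ $(1\le i\le k)$ has $O(Z^{2r-k(k+1)/2+\varepsilon})$ integer solutions in $[0,Z]^{2r}$, uniformly in the $\delta_i$. Theorem 1 needs only the elementary case $k=2$.

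## 2. Tangencies

Consider rational functions over $\mathbb F_p$ whose numerators and denominators have degree at most a constant $\Delta$. Two *distinct* such functions are **$j$-tangent** at $x\in\mathbb F_p$ if neither has a pole at $x$ and their difference vanishes there to order at least $j\ge1$.

The next lemma is a version of the tangency bounds of Ellenberg, Solymosi and Zahl [ESZ] and of Zahl [Z]. We include a proof by the same polynomial method.

**Lemma 3.** *In a set of $n$ such functions, there are $O(n^{1+1/j})$ pairs $(R,x)$ for which $R$ is $j$-tangent at $x$ to another member of the set.*

*Proof.* Let $K=\lceil Cn^{1/j}\rceil$, where $C\ge2\Delta$ is a large constant. If $K\ge p$, the trivial bound $np$ suffices. Assume $K<p$, and write $\mathbf R=(X,R,R',\dots,R^{(j-1)})$.

Take any nonempty subfamily. The polynomials $P(X,Y_0,\dots,Y_{j-1})$ of degree at most $K$ form a space of dimension $\gg K^{j+1}$. Each identity $P(\mathbf R)=0$ imposes $O(K)$ linear conditions. Hence some nonzero $P$ satisfies this identity throughout the subfamily. Choose one of least degree.

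Let $i$ be the largest index such that $Y_i$ occurs in $P$. Since $K<p$, the derivative $P_i=\partial P/\partial Y_i$ is nonzero. By minimality, $P_i(\mathbf R)\ne0$ for some $R$ in the subfamily.

Suppose that $\tilde R$ in the subfamily is $j$-tangent to $R$ at $x$. The order $m$ of $\tilde R-R$ at $x$ satisfies $i<m\le2\Delta<p$. Thus $(\tilde R-R)^{(a)}$ has order exactly $m-a$ for $a\le i$. Taylor's formula gives
$$0=P(\tilde{\mathbf R})-P(\mathbf R)\equiv P_i(\mathbf R)\,(\tilde R-R)^{(i)}\pmod{(X-x)^{m-i+1}}.$$
So $x$ is one of the $O(K)$ zeros of $P_i(\mathbf R)$.

Remove $R$ and repeat. This orders the set so that each function is $j$-tangent to later ones at $O(K)$ points. In a maximal group of functions mutually tangent at $x$, this counts all but the last, hence at least half. The total is $O(nK)$. ∎

**Lemma 4.** *Give the functions positive integer weights $w(R)$ with sum $m$. Let $Z(R,x)$ be the total weight of those $\tilde R$ which are $j$-tangent to $R$ at $x$ and have $w(\tilde R)\ge w(R)$. Then for $J\ge j$,*
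$$\mathbb E_{x\in\mathbb F_p}\sum_Rw(R)\big(p^jZ(R,x)\big)^{1/J}\ll m^{1+1/J}\log2m.$$

*Proof.* Fix $1\le z\le m$, and select each $R$ independently with probability $\min(1,w(R)/z)$. The number selected has mean square $O((m/z)^2)$.

If $z\le Z(R,x)<2z$, then $w(R)<2z$. So $R$ is selected with probability at least $w(R)/(2z)$. Independently, some function $j$-tangent to $R$ at $x$ is selected with probability at least $1/2$. Lemma 3 therefore gives
$$\sum_{(R,x):\ z\le Z(R,x)<2z}w(R)\ll z(m/z)^{1+1/j}.$$
Multiplying by $z^{1/j}$ and summing over dyadic $z$ proves the case $J=j$. Hölder's inequality gives the rest. ∎

We now pass to prime powers. For $V\le q$, let $\mathcal V$ be the set of multisets $\mathbf v=\{v_1,\dots,v_r\}$ of integers in $[1,V]$. Put
$$f_{\mathbf v}(X)=\prod_i(X+v_i),\qquad R_{\mathbf v}=f'_{\mathbf v}/f_{\mathbf v}.$$
Let $\mathcal P$ be a set of $O(1)$ primes exceeding $V$ and $r$. The $R_{\mathbf v}$ are distinct modulo each $p\in\mathcal P$, since their poles and residues determine $\mathbf v$.

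For $t\ge1$, $c\ge0$ and $x\in\mathbb Z_p$, call $\mathbf v,\mathbf w$ **$(t,c)$-close at $x$** if
$$p\nmid f_{\mathbf v}(x)f_{\mathbf w}(x)\quad\text{and}\quad(R_{\mathbf v}-R_{\mathbf w})(x+p^tX)\in p^c\mathbb Z_p[[X]].$$
Call them $(0,c)$-close if $c=0$ or $\mathbf v=\mathbf w$. These relations are symmetric and transitive, and depend only on $x$ modulo $p^t$.

A **type** $\tau$ assigns a bounded pair $(t_p,c_p)$ to each $p\in\mathcal P$. Put $|\tau|=\prod p^{c_p}$. We call $\mathbf v,\mathbf w$ $\tau$-close at an integer $\lambda$ if they are $(t_p,c_p)$-close at $\lambda$ for every $p\in\mathcal P$. For $\mathbf v\in B\subseteq\mathcal V$, let $\mathcal N_\tau(\mathbf v,\lambda)$ count the $\mathbf w\in B\setminus\{\mathbf v\}$ which are $\tau$-close to $\mathbf v$ at $\lambda$.

**Proposition 5.** *If $J\ge1$ and $J\ge c_p$ for every $p$, then*
$$\mathbb E_\lambda\sum_{\mathbf v\in B}\big(|\tau|\,\mathcal N_\tau(\mathbf v,\lambda)\big)^{1/J}\lesssim|B|^{1+1/J}.$$

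*Proof.* We induct on $\sum t_p$. If this sum is zero, then $|\tau|=1$ or $\mathcal N_\tau=0$, and the claim is trivial.

Suppose that $\tau$ has the pair $(t+1,c)$ at $p$. For $0\le a\le c$, let $\tau_a$ be the type with this pair replaced by $(t,a)$. Fix $\lambda$ at the other primes. At $p$, write $\lambda=\lambda_0+p^tx$, with $0\le\lambda_0<p^t$ fixed and $x$ varying modulo $p$. The $\tau_a$-classes do not depend on $x$.

Let $a<c$, and let $A\subseteq B$ be a $\tau_a$-class with $|A|\ge2$. If $t\ge1$, choose $\mathbf v_0\in A$ and label each $\mathbf v\in A$ by
$$p^{-a}(R_{\mathbf v}-R_{\mathbf v_0})(\lambda_0+p^tX)\bmod p,$$
which is a polynomial of degree at most $a$. If $t=0$, then $a=0$, and we use the label $R_{\mathbf v}\bmod p$.

Weight each label by its multiplicity in $A$. Let $Z_a(\mathbf v,x)$ be the quantity of Lemma 4 for the label of $\mathbf v$, with $j=c-a$. Set $Z_a=0$ outside these classes. Since $|\tau|=p^{c-a}|\tau_a|$, Lemma 4 gives
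$$\mathbb E_x\sum_{\mathbf v\in A}(|\tau|Z_a)^{1/J}\lesssim|\tau_a|^{1/J}|A|^{1+1/J}\ll\sum_{\mathbf v\in A}(|\tau_a|\mathcal N_{\tau_a})^{1/J}.\tag{3}$$

Suppose $\mathbf v\ne\mathbf w$ are $\tau$-close, and take the largest $a\le c$ for which they are $\tau_a$-close. If $a<c$, their labels are distinct. The labels are also $(c-a)$-tangent at $x$: if an integral series $E$ satisfies $E(x+pX)\equiv0\pmod{p^{c-a}}$, then its first $c-a$ Taylor coefficients at $x$ vanish modulo $p$.

Hence each such pair is counted, at one of its two members at least, by $Z^*=\mathcal N_{\tau_c}+\sum_{a<c}Z_a$. For a $\tau$-class $K$ with $|K|\ge2$, it follows that
$$\binom{|K|}2\le\sum_{\mathbf v\in K}\min(|K|,Z^*)\le|K|^{1-1/J}\sum_{\mathbf v\in K}(Z^*)^{1/J}.$$
Therefore $\sum_{\mathbf v}\mathcal N_\tau^{1/J}\le4\sum_{\mathbf v}(Z^*)^{1/J}$. Now apply (3) and the induction hypothesis. ∎

The next lemma bounds complete sums in terms of closeness. Given $3\le k\le7$, put $s=\lfloor k/3\rfloor$. Call $(t,c)$ **admissible** if $(t,c)=(0,0)$, or if $1\le t\le s$ and $2t\le c\le k-t$.

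**Lemma 6.** *Let $p>\max(V,r,7)$, let $\chi$ be primitive modulo $p^k$, and let $\mathbf v\ne\mathbf w$. Put*
$$A(x)=\left|\int_{\mathbb Z_p}\chi(f_{\mathbf v}(x+p^sz))\,\overline\chi(f_{\mathbf w}(x+p^sz))\,dz\right|.$$
*There are functions $\mu_t\ge0$ modulo $p^s$, depending on $\mathbf v,\mathbf w$, such that $\mu_t$ has mean $O(1)$ on every class modulo $p^t$ and*
$$A(x)\ll\sum_{(t,c)\text{ admissible}}p^{-(k-t-c)/2}\mu_t(x)\,\mathbf 1[\mathbf v,\mathbf w\text{ are }(t,c)\text{-close at }x].$$

*Proof.* Take $\mu_s=1$. We may assume $p\nmid f_{\mathbf v}(x)f_{\mathbf w}(x)$. Write $E=R_{\mathbf v}-R_{\mathbf w}$, $E(x+X)=\sum E_iX^i$, and $c=\min_i(\operatorname{ord}_pE_i+is)$.

If $c\ge k-s$, use $A\le1$ and the pair $(s,k-s)$. Otherwise put $\kappa=k-s-c\ge1$. By (P), the integrand is a constant of modulus one times
$$e\Big(Cp^{-k}\sum_iE_i\frac{(p^sz)^{i+1}}{i+1}\Big)=e(\Psi(z)/p^\kappa).$$
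Here the terms with $i\ge k$ may be dropped, so $\Psi\in\mathbb Z_p[z]$. Its reduction has degree between $1$ and $1+c/s$.

If $c\ge2s$, then $\kappa\le2$, and (S) gives the claim with the pair $(s,c)$.

If $c<2s$, then (S) shows that $A(x)=0$ unless the reduction is quadratic. In that case $t=\operatorname{ord}_pE_1=c-s$ is less than $s$, we have $\operatorname{ord}_pE_0\ge s+t$, and
$$A(x)\ll p^{-(k-3t)/2}p^{s-t}.$$
We use the pair $(t,2t)$, and let $\mu_t$ be $p^{s-t}$ times the indicator of these $x$.

For $t=0$, such an $x$ is a nonsingular root of $E$ modulo $p^s$, so it lies in $O(1)$ classes modulo $p^s$. For $t=1$ we have $s=2$, and $\mathbf v,\mathbf w$ are $(1,2)$-close at $x$. Moreover $p^{-2}E(x+pX)$ reduces to a nonzero polynomial of degree at most two. So at most two classes modulo $p^2$ occur in any class modulo $p$. In both cases $\mu_t$ has the required means. ∎

## 3. The Burgess argument

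From now on $\chi$ is primitive. We allow $d=0$, in which case $D=0$.

**Proposition 7.** *Let $r>\max(D,3)$, $W=q^{1/(2(r-D))}$ and $N=q^{1/4}W^{1/2}Y$ with $Y\ge1$. Suppose $q=q_0q_1$, where $(q_0,q_1)=1$ and $q_1$ is cubefull. Assume:*

*(a) $q_1\le q^{1/2}/W$ and $Y^4\le q_0$.*

*(b) If $p^k\|q_0$ with $k\ge3$, then $p>q^{1/8}$, $p>q^{1/(2r-2\max(D,1))}$ and $p\ge Y^{1+\lfloor k/3\rfloor}$.*

*Then $|S|\lesssim NY^{-1/r}$.*

This conclusion is exactly (1) when $d=0$, and (2) when $d\ge1$.

*Proof.* **Step 1: parameters.** Write $q_1=h^2m$ with $m$ squarefree, so that $m\mid h$. Set
$$U=\left\lfloor\frac N{q_1^{1/2}W}\right\rfloor,\qquad V=\begin{cases}\lfloor\min(Wm^{1/2},\,q^{1/(2r-2)})\rfloor,&d=0,\\ \lfloor W\rfloor,&d\ge1.\end{cases}$$
Then $U\ge1$, $hUV\le N$ and $NU\asymp Y^2q_0^{1/2}$. Let $\mathcal P$ be the set of primes in (b). There are at most two of them, they exceed $V$, and their exponents are at most seven.

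Put $d'=\max(d,2)$ and $D'=d'(d'+1)/2$, so that $r>D'$. Set $m_i=\infty$ for $i\le d$. For the remaining $i\le d'$, set $m_1=2hm$ and $m_2=2m$. Congruence modulo $\infty$ means equality.

Partition $\mathcal V$ into **classes** according to the power sums $\pi_i=\sum_av_a^i$ modulo $m_i$, for $i\le d'$. There are $O(L)$ classes, where $L=\prod_{i\le d'}\min(m_i,V^i)$. We claim that
$$Lq_0^{1/2}\ll V^r.\tag{4}$$
For $d\ge2$ this is immediate. For $d\le1$, the left side is $O(Vq^{1/2})$, which suffices if $V\asymp q^{1/(2r-2)}$. In the remaining case $d=0$ and $V\asymp Wm^{1/2}$, and the left side is at most $4hm^2q_0^{1/2}=4q^{1/2}m^{3/2}\ll V^r$.

**Step 2: amplification.** Let $n$ range over $(M-N,M+N]$, and let $u$ range over the integers in $[1,U]$ coprime to $q$. The number of such $u$ is at least $\max(1,U\varphi(q)/q-2^{\omega(q)})\gtrsim U$.

Shift the summation variable in $S$ by $huv$, and average over $u$ and $1\le v\le V$. For fixed $n,u$, the condition $M<n+huv\le M+N$ restricts $v$ to an interval. Removing it by Fourier completion costs a logarithm. Thus for some real $\alpha$,
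$$|S|\lesssim N\,\mathbb E_{n,u}\big|\mathbb E_v\,\chi(n+huv)e(F(n+huv)+\alpha v)\big|.$$

Write $\chi=\psi\psi_1$, with moduli $q_0$ and $q_1$, and expand the $r$-th power of the inner average. The phase $\sum_aF(n+huv_a)$ is constant on each class. So is $\psi_1(\prod_a(n+huv_a))$, because $q_1\mid h^3$ and hence
$$\prod_a(n+huv_a)\equiv n^r+n^{r-1}hu\,\pi_1+n^{r-2}h^2u^2\,\frac{\pi_1^2-\pi_2}2\pmod{q_1}.$$
With $\lambda\equiv n(hu)^{-1}\pmod{q_0}$, we obtain
$$|S|\lesssim N\,\mathbb E_{n,u}T(\lambda)^{1/r},\qquad T(\lambda)=V^{-r}\sum_{\text{classes }\mathcal C}\Big|\sum_{\mathbf v\in\mathcal C}a_{\mathbf v}\psi(f_{\mathbf v}(\lambda))\Big|.\tag{5}$$
The coefficients $a_{\mathbf v}$ are independent of $n,u$ and satisfy $|a_{\mathbf v}|\le r!$.

For $g\mid q_0$ and any function $\Phi\ge0$ modulo $g$, we have
$$\mathbb E_{n,u}\Phi(\lambda)\lesssim\Big(1+\frac g{NU}\Big)^{1/2}\big(\mathbb E_{x\bmod g}\Phi(x)^2\big)^{1/2}.\tag{6}$$
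By Cauchy–Schwarz, it suffices to show that $n_1u_2\equiv n_2u_1\pmod g$ has $\lesssim NU(1+NU/g)$ solutions. For fixed $u_1,u_2$, subtracting one solution lets us assume $|n_i|\le2N$. The divisor bound then handles $n_1n_2\ne0$. The other solutions number $O(U^2(1+N/g))$. This proves (6).

**Step 3: primes of exponent at most two.** Let $q_2$ be the part of $q_0$ made of such primes. For $p\mid q_2$ with $p>2r$, write $\mathbf v\approx_p\mathbf w$ if each residue modulo $p$ has multiplicities in $\mathbf v$ and $\mathbf w$ that are congruent modulo the order of the local character $\chi_p$. In that case no residue occurs exactly once among the $2r$ entries, so at most $r$ residues occur.

If $\mathbf v\not\approx_p\mathbf w$ and $p^k\|q_2$, the mean of $\chi_p(f_{\mathbf v})\overline{\chi_p}(f_{\mathbf w})$ is $O(p^{-k/2})$. For $k=1$ this is (W). For $k=2$, (P) shows that only the $O(1)$ roots of $R_{\mathbf v}-R_{\mathbf w}$ modulo $p$ contribute. For $p\le2r$ the same bound is trivial.

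Let $b$ range over squarefree divisors of $q_2$ with all prime factors above $2r$. Write $\mathbf v\approx_b\mathbf w$ if $\mathbf v\approx_p\mathbf w$ for all $p\mid b$. The mean modulo $q_2$ is then
$$\lesssim q_2^{-1/2}\sum_bb^*\,\mathbf 1[\mathbf v\approx_b\mathbf w],\qquad b^*=\min(b,q_0^{1/2}).\tag{7}$$

Divide each class into **$b$-blocks** under $\approx_b$, and let $\Sigma_b$ be the sum of $|B|^2$ over all $b$-blocks $B$. We claim that
$$\sum_bb^*\Sigma_b\lesssim V^{2r}/L.\tag{8}$$
It suffices to count ordered tuples.

*Suppose $b>V$.* For each $p\mid b$, some $r$ of the $2r$ entries are congruent modulo $p$ to earlier entries. There are $\lesssim1$ possible patterns. For each pattern, the $i$-th entry is determined by the earlier ones modulo some $b_i\mid b$, where $\prod b_i=b^r$. Since $\min(b_i,V)\ge b_i^{\log V/\log b}$, we get
$$\prod_i(1+V/b_i)\ll V^r.$$
Thus $\Sigma_b\lesssim V^r$, which is acceptable by (4).

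*Suppose $b\le V$*, and put $Z=V/b$. There are $\lesssim b^r$ related pairs of residue vectors modulo $b$. Let $n(\mathcal C,\mathbf a)$ count the tuples in $\mathcal C$ congruent to $\mathbf a$ modulo $b$. By Cauchy–Schwarz,
$$\Sigma_b\lesssim b^r\max_{\mathbf a}\sum_{\mathcal C}n(\mathcal C,\mathbf a)^2.$$
By orthogonality the last sum equals $\int\prod_{i\le r}|g_{a_i}(\theta)|^2d\theta$. Here $g_a(\theta)=\sum_{v\le V,\,v\equiv a\,(b)}e(\theta_1v+\dots+\theta_{d'}v^{d'})$, and we integrate over the characters of $\mathbb Z^{d'}$ that detect congruence modulo the $m_i$.

By Hölder's inequality we may take all $a_i$ equal to one $a\in[1,b]$. Write the entries as $a+bz$ with $0\le z\le Z$. Since $(b,2hm)=1$, the differences $\delta_i$ of the power sums of the $z$'s satisfy $\delta_i\equiv0\pmod{m_i}$. By (V), the number of solutions is
$$\lesssim Z^{2r-D'}\prod_{i\le d'}(1+Z^i/m_i)\ll Z^{2r}b^{D'}/L.$$
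Thus $\Sigma_b\lesssim b^{D'-r}V^{2r}/L\le V^{2r}/(bL)$. This proves (8).

**Step 4: deletion.** Consider the types $\tau$ that are admissible at every $p\in\mathcal P$. For each, let $J$ be the largest of $1$ and the $c_p$. Call $(\mathbf v,\lambda)$ **bad** if, for some $b$ and some such $\tau$,
$$|\tau|\,\mathcal N_\tau(\mathbf v,\lambda)>Y^J|B|.\tag{9}$$
Here $B$ is the $b$-block containing $\mathbf v$, and $\mathcal N_\tau$ is computed in $B$. Badness depends only on $\lambda$ modulo $Q=\prod_{p\in\mathcal P}p^{\lfloor k_p/3\rfloor}\le q_0^{1/3}$, where $p^{k_p}\|q_0$.

Let $\rho(\lambda)$ be $V^{-r}$ times the number of bad $\mathbf v$. Proposition 5 and Markov's inequality give
$$\mathbb E_\lambda\rho(\lambda)\lesssim Y^{-1}.\tag{10}$$

Let $G_{\mathcal C}(\lambda)$ be the inner sum of $T(\lambda)$ with the bad terms deleted. Expand $|G_{\mathcal C}|^2$, and average first over $\lambda$ in a fixed class modulo $Q$. This average factors by the Chinese remainder theorem. The diagonal terms contribute $O(V^r)$ in total. To the other terms we apply (7) and Lemma 6.

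In the term belonging to a given $b$ and $\tau$, we keep only the condition that (9) fails for this $b$ and $\tau$. This condition and $\tau$-closeness both depend only on $\lambda$ modulo $\prod p^{t_p}$. So the factors $\mu_{t_p}$ average to $O(1)$. By Proposition 5,
$$\mathbb E_\lambda\sum_{\mathbf v\in B,\ (9)\text{ fails}}\mathcal N_\tau(\mathbf v,\lambda)\lesssim|\tau|^{-1}(Y^J|B|)^{1-1/J}|B|^{1+1/J}=\frac{Y^{J-1}|B|^2}{|\tau|}.$$
Consequently
$$\sum_{\mathcal C}\mathbb E_\lambda|G_{\mathcal C}|^2\lesssim V^r+q_0^{-1/2}\sum_bb^*\Sigma_b\sum_\tau Y^{J-1}\prod_{p\in\mathcal P}p^{-(c_p-t_p)/2}.$$

Each term of the sum over $\tau$ is at most one. Indeed, suppose $J=c_p\ge2$. If $t_p=1$, then $p\ge Y^2$ by (b). If $t_p=2$, then $p\ge Y^3$ and $c_p\ge4$. In both cases $p^{(c_p-t_p)/2}\ge Y^{c_p-1}$.

Put $T_0=V^{-r}\sum_{\mathcal C}|G_{\mathcal C}|$. Cauchy–Schwarz, (8) and (4) give
$$\mathbb E_\lambda T_0^2\lesssim LV^{-r}+q_0^{-1/2}\ll q_0^{-1/2}.$$

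**Step 5: conclusion.** We have $T\ll T_0+\rho$. By (6) with $g=q_0$, and by (a),
$$\mathbb E_{n,u}T_0\lesssim(q_0^{-1/2}+Y^{-2})^{1/2}\ll Y^{-1}.$$
By (6) with $g=Q\ll NU$, and by (10),
$$\mathbb E_{n,u}\rho^{1/r}\lesssim(\mathbb E_\lambda\rho^{2/r})^{1/2}\le(\mathbb E_\lambda\rho)^{1/r}\lesssim Y^{-1/r}.$$
Inserting these in (5) and using Hölder's inequality proves the proposition. ∎

## 4. Differencing

Put $\gamma_2=1/5$, and $\gamma_l=1/(2^l+2)$ for $l\ge3$.

**Proposition 8.** *Let $l\ge2$ and $d\le l+1$. Suppose $q=h_1\cdots h_lm$ with $h_i\le N\le q$. The factors need not be coprime. Then*
$$\frac{|S|}N\lesssim\sum_{i=1}^l\Big(\frac{h_i}N\Big)^{1/2^i}+\Big(\frac{m^{1/2}}N+m^{-\gamma_l}\Big)^{1/2^l}.$$

For positive integers $a_1,\dots,a_l$ with product $a$, define
$$f=\prod_{\omega\in\{0,1\}^l}\Big(X+\sum_i\omega_ia_i\Big)^{(-1)^{l-\sum\omega_i}}=\frac{f_+}{f_-},\qquad H=f_+f_-,$$
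where $f_\pm$ is the product of the factors with exponent $\pm1$.

As a polynomial in $X$ and the $a_i$, the difference $f_+-f_-$ vanishes when any $a_i$ does. Hence
$$f=1+aG_0/f_-,\qquad f'/f=aG/H,\qquad G_0,G\in\mathbb Z[X].$$
Since $f'/f$ is an $l$-fold difference of $1/X$, at infinity we have $G/H\sim\pm l!\,X^{-l-1}$ and $G_0/f_-\sim\pm(l-1)!\,X^{-l}$.

Let $p^k\|q$ and $p^\kappa\|q/(q,a)$. Put $\Omega=\{x\in\mathbb Z_p:p\nmid H(x)\}$. Let $\phi_p=\chi_p(f)$ on $\Omega$, and $\phi_p=0$ elsewhere. If $\kappa=0$, then $\phi_p$ is the indicator of $\Omega$. Otherwise it has period $p^\kappa$, and we put
$$\widehat\phi_p(\xi)=\int_\Omega\phi_p(x)e(-\xi x/p^\kappa)\,dx\qquad(\xi\in\mathbb Z).$$

**Lemma 9.** *Let $\kappa\ge1$.*

*(i) For all $\xi$, we have $\widehat\phi_p(\xi)\ll p^{-\gamma_l\kappa}$.*

*(ii) There are sets $\Xi_0,\dots,\Xi_\kappa$, with $\Xi_c$ contained in $O(1)$ classes modulo $p^c$, such that every $\xi$ lies in some $\Xi_c$ for which $\widehat\phi_p(\xi)\ll p^{c-\kappa/2}$.*

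*Proof.* Take $\Xi_0=\mathbb Z$. We may assume that $p^\kappa$ is large.

If $\kappa=1$, we show that (W) gives $\widehat\phi_p\ll p^{-1/2}$.

- If $k\ge2$, then $\phi_p=e(C'G_0/(pf_-))$ on $\Omega$ for a unit $C'$. Modulo $p$, the function $G_0/f_-$ is nonzero and vanishes at infinity, so it has a finite pole.
- If $k=1$, then $p\nmid a$. The orders of the zeros and poles of $f$ modulo $p$ are the coefficients of $\prod(T^{a_i}-1)$ modulo $T^p-1$. Let $\ell$ be a prime dividing the order of $\chi_p$. The product is nonzero at a primitive $p$-th root of unity in $\overline{\mathbb F}_\ell$, so some coefficient is not divisible by $\ell$.

Now let $\kappa\ge2$. In the rest of this proof $|\cdot|$ is the $p$-adic absolute value. With $C$ as in (P), define the unit $C'=Ca/p^{k-\kappa}$, and put
$$g=C'G/H,\qquad P=C'G-\xi H.$$
By (P), moving from $x\in\Omega$ to $x+z$ with $z\in2p\mathbb Z_p$ multiplies the integrand by
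$$e\Big(p^{-\kappa}\sum_{i\ge0}E_i\frac{z^{i+1}}{i+1}\Big),\tag{11}$$
where the $E_i$ are the Taylor coefficients of $g-\xi=P/H$ at $x$.

Put $j=3$ if $l=2$, and $j=2^l$ otherwise. At every $x\in\mathbb Z_p$, some Taylor coefficient of $P$ of order at most $j$ has absolute value $\gg1$. For $j=2^l$ this holds because $H$ is monic of degree $2^l$, while $G$ has smaller degree and leading coefficient $\pm l!$. For $l=2$ we have $G=f_+'=f_-'$, $H'=G(f_++f_-)$ and $H'''=12G$. The claim then follows from
$$12P'-(f_++f_-)P'''=24C'.$$

Let $\delta(x)$ be the smaller of $1$ and the distance from $x$ to the zeros of $P$ in $\overline{\mathbb Q}_p$. Factoring $P$ shows that its $i$-th Taylor coefficient has absolute value at most $|P(x)|\delta(x)^{-i}$. Since $1/H$ has integral Taylor coefficients on $\Omega$, we get
$$|E_i|\le|P(x)|\,\delta(x)^{-i},\qquad|P(x)|\gg\delta(x)^j.\tag{12}$$

*Localization.* Let $\varrho(x)$ be the largest integral power of $p$ strictly below $\delta(x)$ if $p>2^l+1$, and strictly below $\delta(x)/p$ otherwise. Both $\delta$ and $|P|$ are constant on the disc of radius $\varrho(x)$ about $x$. These discs therefore partition $\Omega$, apart from the zeros of $P$.

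We have $\varrho/\delta<p^{-1/(p-1)}$. For $p>2^l+1$ this holds because the zeros of $P$ have degree at most $2^l$ over $\mathbb Q_p$, which forces $\varrho/\delta\le p^{-1/2^l}$. Since $\operatorname{ord}_p(i+1)\le i/(p-1)$, the linear term of (11) strictly dominates on each disc. By (S), the disc contributes zero unless $|P|\varrho\le p^{-\kappa}$, and then
$$|P(x)|\,\delta(x)\ll p^{1-\kappa}.\tag{13}$$

We may assume that some disc contributes. Among these discs choose a point $x$ with $\delta(x)$ maximal. Let $p^{-t}$ be the largest integral power of $p$ not exceeding $\delta(x)$. By (12) and (13), $\delta(x)^{j+1}\ll p^{1-\kappa}$, so $t\ge1$. All contributing points lie within $\delta(x)$ of a zero of $P$, hence in $O(1)$ classes modulo $p^t$. Therefore
$$\widehat\phi_p(\xi)\ll p^{-t},\qquad p^{-t(j+2)}\le\delta(x)^{j+1}/p\ll p^{-\kappa}.$$
This proves (i).

*Exceptional frequencies.* For $c\ge1$ and a large constant $C_0$, put
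$$\Xi_c=\{\xi:\ \max(|g(x)-\xi|,|g'(x)|)\le C_0p^{-c}\text{ for some }x\in\Omega\}.$$

- If $\kappa\le2t$, take $c=0$.
- If $\kappa\ge2t+2$, take $c=\lceil\kappa/2\rceil-t$. At our chosen point, (12) and (13) bound both $|g(x)-\xi|$ and $|g'(x)|$ by $O(p^{1-\kappa+2t})=O(p^{-c})$.
- If $\kappa=2t+1$, take $c=1$ when $\xi\in\Xi_1$. Otherwise $c=0$ works. This is trivial for bounded $p$. For large $p$, the $O(1)$ zeros of $g-\xi$ modulo $p$ in $\Omega$ are simple, and we apply (S) to (11) on each class modulo $p$.

It remains to cover $\Xi_c$. Put $\eta=C_0p^{-c}$. We may assume $\eta<|(l+1)!|$, since otherwise $p^c=O(1)$. Write $g'=G_1/H^2$, where $G_1$ has leading coefficient $\pm C'(l+1)!$. Every $x\in\Omega$ with $|g'(x)|\le\eta$ is then at distance less than one from a zero of $G_1$.

Group these $x$ by a nearest zero, and in each group choose a point $x_0$ farthest from that zero. If $x_0+z$ is in the same group, then $|z|\le1/p$. Also the $i$-th Taylor coefficient of $G_1$ at $x_0$ has absolute value at most $\eta|z|^{-i}$. Multiplying by the integral series for $H^{-2}$ and integrating term by term gives
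$$|g(x_0+z)-g(x_0)|\le\eta\max_{i\le\deg G_1,\ n\ge0}(i+n+1)p^{-n-1}\ll\eta.$$
Thus $\Xi_c$ is covered by $O(1)$ discs of radius $O(p^{-c})$. ∎

*Proof of Proposition 8.* Apply van der Corput's inequality $l$ times, with shifts $a_i=h_iv_i$, where $1\le v_i\le N/h_i$. This gives
$$\Big(\frac{|S|}N\Big)^{2^l}\ll\sum_i\Big(\frac{h_i}N\Big)^{2^{l-i}}+\mathbb E_{v_1,\dots,v_l}\frac1N\Big|\sum_{n\in I}e(\alpha n)\prod_{p\mid q}\phi_p(n)\Big|.\tag{14}$$
The real number $\alpha$ and the interval $I$, which contains at most $N$ integers, depend on the $v_i$.

Put $m'=q/(q,a)=m/(m,v_1\cdots v_l)$. By inclusion–exclusion, $\prod_{p\mid q,\,p\nmid m'}\phi_p$ is a signed sum of $\lesssim1$ indicators of progressions, with moduli $w$ coprime to $m'$. On each progression, expand $\phi=\prod_{p\mid m'}\phi_p$ in its Fourier series. The resulting sum is
$$\ll\sum_{\xi\bmod m'}|\widehat\phi(\xi)|\min\big(N,\|w\xi/m'+w\alpha\|^{-1}\big).$$

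By Lemma 9 and the Chinese remainder theorem, the $\xi$ split into $\lesssim1$ sets. Each set lies in one class modulo some $b\mid m'$, and on it
$$|\widehat\phi(\xi)|\lesssim\min\big(b\,m'^{-1/2},\,m'^{-\gamma_l}\big).$$
On such a class the points $w\xi/m'$ are $b/m'$-spaced modulo one, so the factors $\min(N,\cdot)$ sum to $\lesssim N+m'/b$. Hence the sum over $n$ in (14) is $\lesssim m'^{1/2}+Nm'^{-\gamma_l}$.

Finally, $m'\le m$ and $m'^{-\gamma_l}\le m^{-\gamma_l}\prod_i(m,v_i)$. Each $(m,v_i)$ has average at most the number of divisors of $m$. The proposition follows. ∎

## 5. Proofs of the theorems

Let $r>\max(D,3)$, and write
$$N=q^\nu,\qquad\nu=\frac14+\frac1{4(r-D)}+y,\qquad\sigma=\frac yr.$$
The desired bound is $|S|\lesssim Nq^{-\sigma}$, which is trivial for $y\le0$. Put $\beta_i=\nu-2^i\sigma$.

**Lemma 10.** *Suppose $0<y\le1/12$, $l\ge2$, $d\le l+1$ and $2^l\le r$. Then $|S|\lesssim Nq^{-\sigma}$, provided that some $\theta\le1/6$ satisfies:*

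*(A) $\theta\ge\max\{1/8,\ 1/(2r-2\max(D,1)),\ \min(3y,1/6)\}$.*

*(B) $\gamma_l(2\beta_l-\theta)\ge2^l\sigma$.*

*(C) Either $l\ge3$ and $\theta=1/8$; or $l=2$, $2\theta\le\beta_1$, $\beta_2\ge2/7$ and $2\beta_1+8\beta_2\ge3$.*

*Proof.* Since $2^l\le r$, we have $\beta_i\ge1/4+1/(4(r-D))$ for $i\le l$. Put
$$\Lambda=1-2\beta_l\le\frac12-\frac1{2(r-D)}.$$
Let $q_1$ be the product of the $p^k\|q$ with $k\ge3$ and $p\le q^\theta$.

*Suppose $q_1\le q^\Lambda$.* We apply Proposition 7 with $Y=q^y$. Condition (a) is clear. For (b), note that $\theta\ge2y$. If some $p>q^\theta$ has exponent $k\ge6$, then $\theta<1/6$, and so $\theta\ge3y$. Thus (b) follows from (A).

*Suppose $q_1>q^\Lambda$.* List the prime factors of $q_1$ with multiplicity, in decreasing order. Starting from $h_1=\dots=h_l=1$, multiply these primes in turn into $h_l$, then into $h_{l-1}$, and so on. Close $h_i$ when the next prime would make it exceed $q^{\beta_i}$. Stop as soon as $\prod h_i\ge q^\Lambda$.

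We claim that the process stops before all the $h_i$ are closed. Suppose not. A closed $h_i$ containing at least two primes exceeds $q^{2\beta_i/3}$, because the primes are decreasing.

- If $l\ge3$, each $h_i$ contains at least two primes. Hence $\prod h_i>q^{1/2}>q^\Lambda$.
- If $l=2$, then $h_1$ contains at least two primes. If $h_2$ does too, then $h_1h_2>q^{2(\beta_1+\beta_2)/3}\ge q^\Lambda$.
- If $l=2$ and $h_2$ is a single prime $p$, then the three largest primes all equal $p$, since $q_1$ is cubefull. So $p^2>q^{\beta_2}$, and $h_1h_2\ge p^3>q^{3\beta_2/2}\ge q^\Lambda$.

Each case is a contradiction. When the process stops, $m=q/\prod h_i$ satisfies $q^{2\beta_l-\theta}\le m\le q^{2\beta_l}$. By the definition of $\beta_i$ and by (B), every term in Proposition 8 is $O(q^{-\sigma})$. ∎

**Proof of Theorem 1.** Möbius inversion reduces the problem to primitive characters, at a cost $\lesssim1$. Take $d=0$, and put $\sigma_r=(\nu-1/4)/r-1/(4r^2)$. We may assume $\sigma_r>0$. We have
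$$\sigma_i\ge\sigma_{i+1}\iff\nu-\frac14\ge\frac1{4i}+\frac1{4(i+1)}.$$
So the largest $\sigma_i$ occurs at an index $i\le2r$, and we may replace $r$ by that index. If now $r\le3$, the result is due to Pólya–Vinogradov and Burgess. Otherwise
$$r\ge4,\qquad\frac1{4(r+1)}\le y\le\frac1{4(r-1)},\qquad\beta_i=\frac14+\frac1{4r}+\Big(1-\frac{2^i}r\Big)y.$$

Take $l=2$ for $r\le7$, and $l=3$ for $r\ge8$. Take $\theta=1/6$ for $r=4$, and $\theta=\max(1/8,\min(3y,1/6))$ otherwise. Then (A) holds, and $\theta=1/8$ for $r\ge7$.

Condition (B) follows from these bounds:

| Range | $\gamma_l(2\beta_l-\theta)$ is at least | $2^l\sigma$ is at most |
|---|---|---|
| $r=4$ | $\frac15(\frac58-\frac16)=\frac{11}{120}$ | $\frac1{12}$ |
| $5\le r\le7$ | $\frac15(\frac12-\frac16)=\frac1{15}$ | $\frac1{20}$ |
| $r\ge8$ | $\frac1{10}(\frac12-\frac18)=\frac3{80}$ | $\frac1{28}$ |

It remains to check (C) for $4\le r\le7$. First, $\beta_2\ge1/4+1/28=2/7$. Next,
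$$2\beta_1+8\beta_2=\frac52+\frac5{2r}+\Big(10-\frac{36}r\Big)y\ge3.$$
This is immediate for $r=4,5$. For $r=6$ and $r=7$ it follows from $y\ge1/28$ and $y\ge1/32$ respectively. Finally, $\beta_1>1/4$ always, and $2\theta\le\beta_1$ in each case:

- For $r=4$, we have $\beta_1\ge27/80>1/3$.
- For $r=5$, we have $\beta_1=\frac9{10}\cdot\frac13+\frac1{10}\cdot6y\ge\min(1/3,6y)$.
- For $r=6$, we have $\beta_1\ge7/24+1/42>3/10\ge6y$.
- For $r=7$, we have $2\theta=1/4$.

Lemma 10 completes the proof. ∎

**Proof of Theorem 2.** We may assume $y>0$. Part 2 is Proposition 7 with $q_1=1$.

For part 1, take $l=d+2$ and $\theta=1/8$. The hypothesis $\nu-1/4\le2^{-l-2}$ gives $r-D>2^l$ and $y\le2^{-l-2}\le1/32$. So (A) and (C) hold. Condition (B) holds because
$$\gamma_l(2\beta_l-\theta)\ge\frac3{8(2^l+2)}\ge2^{-l-2}\ge2^l\sigma.$$
Lemma 10 gives (2). ∎
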